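# The search cost problem for a binary search tree with random insertions and Hibbard deletions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a binary search tree of size $n$ in which, over and over, a random key is deleted by Hibbard's algorithm and a new uniform key is inserted. Culberson and Munro conjectured in 1989 that the mean depth of a key in the steady state is asymptotic to $\sqrt{2n/(9\pi)}$. We prove this by reducing it to an extinction problem for the keys between two moving boundaries. That problem is solved, for any fixed order of insertions and deletions that keeps the size close to $n$, with an explicit superharmonic function and a family of approximate exponential eigenfunctions. We also obtain the depth of the key of every rank, the approach to the steady state, and a polylogarithmic bound for the symmetrized algorithm.

**Keywords** binary search tree · Hibbard deletion · extinction probability · birth-death environment · superharmonic function · coalescing random walks

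**Mathematics Subject Classification** 68P05 · 60J05 · 60G42

## 1 Introduction

In a binary search tree, each node holds a key that exceeds all keys in its left subtree and is exceeded by all keys in its right subtree. The cost of finding a key is one plus its depth, the number of proper ancestors of its node. If the tree is grown by inserting $n$ independent uniform keys, the mean depth is asymptotic to $2\log n$. The effect of deletions has been in question since Hibbard (1962). It is usually studied under the following assumptions:

- The tree holds $n$ keys, which are initially independent and uniform on an interval.
- An update deletes a key chosen uniformly among those present, and then inserts a new independent uniform key as a leaf.
- The deletion of a key $x$ held by a node $v$ follows one of the three rules below.

**(H)** If $v$ has no right child, it is removed and its left subtree takes its place. Otherwise the successor of $x$ (the next larger key) is copied into $v$. The node that held the successor has no left child, and is removed and replaced by its right subtree.

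**(K)** As in (H), except that a node $v$ without a left child is itself removed and replaced by its right subtree.

**(S)** A fair coin decides between (H) and its mirror image.

Rule (H) is Hibbard's, and (K) is Knuth's refinement found in textbooks. Hibbard showed that one deletion from a randomly grown tree leaves a tree of random shape. Knott (1975) noticed that this property is lost when further keys are inserted. Exact solutions were found for trees with at most three keys by Jonassen and Knuth (1978), and with four keys by Baeza-Yates (1989). In simulations, Eppinger (1983) saw large trees become markedly worse than random after about $n^2$ updates, while a symmetrized rule made them better than random.

Let $\bar D$ be the average depth of the $n$ keys. On the basis of an approximate model and further simulations, Culberson and Munro (1989) conjectured that, in the steady state of the asymmetric rules,
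$$
\mathbb E\bar D\ \sim\ \sqrt{\frac{2n}{9\pi}}\qquad(n\to\infty);\tag{1}
$$
see also Sec. 6.2.2 in Knuth (1998). They proved the order $\sqrt n$ for the simpler *exact fit domain* model, in which the deleted key is always reinserted, so that the set of keys never changes (Culberson and Munro 1990). For the model above we know of no proof of (1), or even of the order of magnitude. The latest account on which this statement rests is the survey by Panny (2010).

Our main result is a proof of (1). One step parallels the work of Alsmeyer and Raschel (2019) on distylous plant populations. They study two urns, where a new ball joins an urn with fixed probabilities and a ball to be removed is chosen uniformly among all balls. To bound the probability that one urn empties, they condition on the sequence of births and deaths and apply the two resulting transition operators to explicit exponential functions. The keys between two nodes on the left spine of a search tree form such an urn, except that its walls move. Following them, we fix the sequence of births and deaths and use exponential functions. We show that a conservation law then yields the exact asymptotics of its survival probability, and that this probability determines $\mathbb E\bar D$.

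Sec. 2 describes the environment and the urn, and Sec. 3 states and interprets the results. The extinction problem is solved in Sec. 4. The remaining proofs are in Sec. 5 and 6.

## 2 The model in alternative contexts and generalizations

### 2.1 A population in a birth-death environment

We scale the keys to be uniform on $(0,n)$ and allow insertions and deletions in any order. Let $\mathbf e=(e_1,\dots,e_T)\in\{-1,1\}^T$ be a deterministic *environment*, depending on $n$. Step $k$ is an insertion if $e_k=1$ and a deletion otherwise. Let $m_k$ be the number of keys after step $k$, and $U$ the total number of deletions. Our *standing assumption* is
$$
m_T=n\qquad\text{and}\qquad\max_{0\le k\le T}|m_k-n|=o(n).
$$
The classical model corresponds to alternating signs.

Keys carry serial numbers, and a deletion picks one of the live serial numbers uniformly. Given these choices, the live keys are therefore independent and uniform at every step. The initial tree may depend on the initial keys in any way, but not on later choices. We call it *shallow* if its height is at most $\log^2n$ with probability $1-O(1/n)$. Randomly grown trees are shallow (Devroye 1986).

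Time is measured by the clock
$$
t_k:=\Delta_1+\dots+\Delta_k,\qquad \Delta_k:=\frac{n}{m_{k-1}^2}\,\mathbf 1_{\{e_k=-1\}},
$$
and $t_k-t_j$ is the *duration* of the period from step $j$ to step $k$. A given live key is deleted at step $k$ with probability $(1+o(1))\Delta_k$.

### 2.2 A two-urn model with moving walls

Regard the keys as points of the circle $\mathbb R/n\mathbb Z$, or as a periodic subset of $\mathbb R$. The *heir* $(X_k^{j,x})_{k\ge j}$ of a key $x$ alive at step $j$ starts at $x$ and stays on its current key until that key is deleted. It then jumps to the next key on the right. Under (S) it jumps to the right or to the left, according to the coin.

Heirs preserve their order, and two heirs that meet stay together. Let $\mathcal S_{j,k}\subset(0,n)$ be the set of positions at step $k$, reduced modulo $n$, of the heirs of all keys alive at step $j$. Then $\mathcal S_{j,k}\subset\mathcal S_{j',k}$ for $j\le j'\le k$. These objects do not depend on the tree, and their laws are invariant under rotations.

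For two heirs $X\le Y$, the keys in $(X,Y]$ form one urn and the remaining keys the other. A birth goes to the first urn with probability $(Y-X)/n$, and a death strikes a uniformly chosen key. The first urn is empty exactly when $X=Y$.

### 2.3 Related work

The picture of marked keys that drift to the right and merge is due to Culberson and Munro (1989, 1990), and so is the constant in (1). For independent coalescing random walks, the decay of the density like $t^{-1/2}$ is classical (Bramson and Griffeath 1980). Heirs are not independent, because a jump reveals an empty arc through which the next he ir must pass. We avoid computing this interaction by means of a conservation law. The coordinates used in Sec. 6 are a version of the standard corrector for random walks in a random environment.

## 3 Results

### 3.1 Statement of main results

**Theorem 1.** *Under (H) or (K), for any initial tree and any environment with $\liminf U/n^2>1$,*
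$$
\mathbb E\bar D\ \sim\ \sqrt{\frac{2n}{9\pi}}.
$$

The theorem applies however large $U$ is, and so it proves (1). It follows from the next result by passing to subsequences. Let $D_i$ be the final depth of the $i$th smallest key.

**Theorem 2.** *Under (H) or (K), let $U/n^2\to y\in(0,\infty]$. If $y\le1$, assume that the initial tree is shallow. Then, uniformly in $1\le i\le n$,*
$$
\mathbb ED_i\ =\ \sqrt{\frac2\pi}\,\Big(\sqrt{(y\wedge1)n}-\sqrt i\Big)^++o(\sqrt n).
$$
*Consequently, $\mathbb E\bar D\sim(y\wedge1)^{3/2}\sqrt{2n/(9\pi)}$.*

The key step is the following solution of the extinction problem.

**Proposition 1.** *Under (H) or (K), uniformly over intervals $I\subset(0,n)$ and over steps $j<k$ with $n^{1/4}\le t_k-t_j\le3n$,*
$$
\mathbb E|\mathcal S_{j,k}\cap I|\ =\ (1+o(1))\,\frac{|I|}{\sqrt{2\pi(t_k-t_j)}}.
$$

### 3.2 Interpretation of the results

- The *spine*, the path from the root to the smallest key, accounts for the whole leading term.
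- Heirs travel at unit speed. Those found on the spine near $z$ entered at the left end about $z$ time units earlier and have been merging ever since, so their density is $(2\pi z)^{-1/2}$. A search for the $i$th key passes all spine keys above it, and integrating the density gives Thm. 2.
- An heir needs about $n^2$ deletions to cross the whole interval. This is the time scale seen by Eppinger (1983).

### 3.3 An additional result

Without the drift, polynomial growth of the depth does not occur.

**Theorem 3.** *Under (S), if the initial tree is shallow or $U\ge n^3$, then $\mathbb E\bar D=O(\log^{53}n)$.*

The exponent has not been optimized. Simulations suggest the order $\log n$, which we do not prove.

## 4 Quenched harmonic analysis and proof of Prop. 1

### 4.1 The motion of heirs given the environment

Put
$$
L:=\log^2n,\qquad\Lambda:=4L^2,\qquad\eta:=L^2\sqrt n,
$$
and let $n$ be large. A quantity is *negligible* if it is $O(n^{-c})$ for every $c$, uniformly in all parameters. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

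We never consider more than $n^4$ steps, so union bounds over steps and keys are harmless. All random variables below are bounded by a fixed power of $n$, so exceptional events contribute negligible terms to expectations. By Markov's inequality the same is true, w.o.p., for conditional expectations.

A *track* is a sequence $(Q_k)$ in which $Q_k$ is a key alive at step $k$ and is determined by the history up to step $k$. It is *hit* at step $k$ if $Q_{k-1}$ is deleted then. Heirs are tracks.

**Lemma 1.** *W.o.p., the following hold at all steps.*

*(a) Every arc of length $L$ contains a key, and every arc of length $\ell\ge L$ contains at most $3\ell$ keys.*

*(b) No key survives a period of duration $L$.*

*(c) For $\ell\ge L$, a given track is hit at most $3\ell$ times in any period of duration at most $\ell$.*

*Proof.* For (a), apply Chernoff's bound to the binomial numbers of keys in a grid of arcs of length about $L/4$. For (b) and (c), recall that the conditional probability of a hit at step $k$ is $(1+o(1))\Delta_k$, and apply Chernoff's bound again. ∎

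In particular, w.o.p. all jumps of heirs are at most $L$, and no heir moves by more than $\Lambda-L$ in a period of duration $L+1$.

For the rest of this section the rule is (H) or (K). We call the starting step $0$ and follow one of two objects:

- a single heir, started from a prescribed serial number;
- a pair of heirs $X\le Y$, started from a prescribed serial number and from the next key on its right.

For a pair we put $G_k:=Y_k-X_k$. Let $\mathcal F_k$ be generated by the deleted serial numbers and by the positions and serial numbers occupied by the heirs, up to step $k$. For a live key $i$ not occupied by an heir, let $H_i$ be the union of the open arcs that the heirs have jumped over during its life. For a pair, the arc $(X_0,Y_0)$ counts as jumped over by $Y$ at step $0$.

**Lemma 2.** *Given $\mathcal F_k$, the live unoccupied keys are independent, and key $i$ is uniform on the complement of $H_i$.*

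*Proof.* We use induction over $k$. A new key is independent of the past and has $H_i=\emptyset$. The choice of a deleted serial number says nothing about the values of the keys. A jump, like the initial choice of $Y_0$, reveals a landing point and its serial number. For every other key, this says exactly that it avoids the arc jumped over, so the product form is preserved. Finally, an heir leaves a key only when that key is deleted, so no live unoccupied key has been revealed. ∎

Let $\mathcal R_k\in\mathcal F_k$ be the event that every $H_i$ lies in the arcs of length $\Lambda$ ending at the current positions of the heirs. For a pair we also require $G_k\le n/2$.

Consider a deletion step $k$, write $m=m_{k-1}$, and condition on $\mathcal F_{k-1}$ within $\mathcal R_{k-1}$. Let $\xi\in[0,L]$ have the law
$$
\mathbb P(\xi>x)=\prod_i\Big(1-\frac{x}{n-|H_i|}\Big)=e^{-mx/n}\Big(1+O\Big(\frac{L^3}{n}\Big)\Big),\qquad0\le x<L,
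$$
the product being over the live unoccupied keys. Then
$$
\frac{\mathbb E\xi}{m}=\Delta_k\Big(1+O\Big(\frac{L^3}{n}\Big)\Big),\qquad\mathbb E\xi^2=2+o(1).\tag{2}
$$
Each heir is hit with probability $1/m$. For a pair with $G_{k-1}>0$, these two events are disjoint. Lem. 2 gives the jump laws.

**(J1)** The jump of a single heir, or of $Y$, truncated at $L$, has the law of $\xi$. Indeed, the arc of length $L$ ahead of it meets no $H_i$ and contains no heir.

**(J2)** The jump of $X$ equals $\xi'\wedge G_{k-1}$, where $\xi'$ is the distance to the next unoccupied key. The variable $\xi'\wedge L$ is stochastically at least $\xi$, because the sets $H_i$ can only exclude keys from the arc ahead. If $G_{k-1}>2\Lambda$, that arc meets no $H_i$, and the truncated jump has the law of $\xi$.

**Lemma 3.** *W.o.p., for all keys $x$ and all steps $j\le k$ with $t_k-t_j\le nL$,*
$$
\big|X_k^{j,x}-x-(t_k-t_j)\big|\le\eta .
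$$

*Proof.* For a single heir, $\mathcal R_k$ holds w.o.p. by Lem. 1. Truncate the increments at $L$, and replace the $k$th by zero outside $\mathcal R_{k-1}$. W.o.p. this changes nothing. By (J1) and (2), the conditional means then add up, w.o.p., to $t_k-t_j+O(L^4)$. The conditional variances add up to at most $v=O(nL)$.

By the inequality of Freedman (1975), a martingale with increments bounded by $L$ and total conditional variance at most $v$ deviates by $a$ or more with probability at most $2\exp(-a^2/(2v+2La))$. For $a=\eta/2$ this is negligible. ∎

It follows that $\mathcal R_k$ holds w.o.p. for a pair as well, as long as $t_k\le nL$.

### 4.2 Harmonic and superharmonic functions

Put $p_k:=\mathbb P(G_k>0)$, the survival probability of the first urn. This sequence is nonincreasing.

**Lemma 4.** *For all $k$, we have $\mathbb EG_k=n/m_0$ and $\mathbb E|\mathcal S_{0,k}|=m_0p_k$.*

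*Proof.* There are $m_0$ pairs of adjacent keys on the circle at step $0$. The distances between their heirs are identically distributed, and they add up to $n$ at every step. The number of positive distances equals $|\mathcal S_{0,k}|$. ∎

Thus the identity function is harmonic on average, whatever the interaction at short range. The next lemma shows that little time is spent in that range.

**Lemma 5.** *We have $\displaystyle\sum_{k:\,t_k\le nL}\Delta_k\,\mathbb P(0<G_{k-1}\le2\Lambda)=O(\Lambda^2)$.*

*Proof.* Put $R:=2\Lambda+2L$ and
$$
\psi(u):=R^2-\big((R-u)^+\big)^2,\qquad g(x):=\psi(x+L)\,\mathbf 1_{\{x>0\}}.
$$
The function $\psi$ is concave, nondecreasing, and nonnegative on $[0,\infty)$. For $G>0$ we therefore have
$$
g\big((G-\xi')^+\big)\le\psi\big(G+L-(\xi'\wedge L)\big).
$$
Insertions do not change $G$. At a deletion step with $G_{k-1}>0$, put $u=G_{k-1}+L$. By (J1) and (J2), and up to a negligible error, the conditional mean increment of $g(G)$ is at most
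$$
\frac1m\,\mathbb E\big[\psi(u+\xi)+\psi(u-\xi)-2\psi(u)\big].
$$
This is always nonpositive. If $G_{k-1}\le2\Lambda$, it equals $-2\mathbb E\xi^2/m\le-\Delta_k$. Take expectations, sum over $k$, and use $0\le g\le R^2$. ∎

Let $K$ be the last step with $t_K\le nL$, continuing the environment with alternating signs if necessary. Put $p(s):=p_{k-1}$ for $t_{k-1}\le s<t_k$ and $k\le K$, and $p(s):=0$ for $s\ge t_K$.

**Lemma 6.** *Fix $c>0$, and let $\lambda=c/t$ with $n^{1/4}\le t\le3n$. Then*
$$
\int_0^\infty e^{-\lambda s}p(s)\,ds\ \sim\ \frac1{\sqrt{2\lambda}}.
$$

*Proof.* Put $\theta:=\sqrt{\lambda/2}$ and
$$
F_k:=\mathbb E\big(1-e^{-\theta G_k}\big),\qquad\varphi(x):=e^{-\theta x}-1+\theta x .
$$
Since $\mathbb EG_k$ is constant by Lem. 4,
$$
F_{k-1}-F_k=\mathbb E\big[\varphi(G_k)-\varphi(G_{k-1})\big].
$$
We evaluate the conditional increment of $\varphi(G)$ at a deletion step, ignoring negligible terms. There are three cases.

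- If $G_{k-1}>2\Lambda$, then $G$ changes by $+\xi$ or by $-\xi$, each with probability $1/m$. Since $\theta L\to0$, formula (2) shows that the mean increment is
$$
\frac2m\,e^{-\theta G_{k-1}}\,\mathbb E(\cosh\theta\xi-1)=(1+o(1))\,\lambda\Delta_k\,e^{-\theta G_{k-1}}.
$$
- If $0<G_{k-1}\le2\Lambda$, then $G$ changes with probability $2/m$ and remains below $3\Lambda$. Since $0\le\varphi(x)\le\theta^2x^2/2$, the mean increment is $O(\lambda\Lambda^2\Delta_k)$.
- If $G_{k-1}=0$, the increment vanishes.

Now $\mathbb E[e^{-\theta G_k};G_k>0]=p_k-F_k$, and this lies in $[0,p_k]$. Hence
$$
F_k=(1+\lambda\Delta_k)F_{k-1}-\lambda\Delta_kp_{k-1}-\varepsilon_k,
$$
where, up to a negligible term and uniformly in $k$,
$$
|\varepsilon_k|\le o(1)\,\lambda\Delta_kp_{k-1}+O(\lambda\Lambda^2)\,\Delta_k\,\mathbb P(0<G_{k-1}\le2\Lambda).
$$
Multiply by $\pi_k:=\prod_{j\le k}(1+\lambda\Delta_j)^{-1}$ and sum over $k\le K$. By Lem. 5,
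$$
F_0-\pi_KF_K=(1+o(1))\,\lambda\sum_{k\le K}\pi_k\Delta_kp_{k-1}+O(\lambda\Lambda^4).
$$
We have $\pi_k\sim e^{-\lambda t_k}$ uniformly in $k\le K$, so $\pi_K$ is negligible. Also $F_0\sim\theta$, because $\mathbb EG_0\to1$ and $G_0\le L$ w.o.p. Finally, $\lambda\Lambda^4=o(\theta)$. The sum is therefore asymptotic to $\theta/\lambda=(2\lambda)^{-1/2}$, and it is also asymptotic to the integral. ∎

### 4.3 Proof of Prop. 1

It suffices to treat an arbitrary sequence of admissible pairs $(j,k)$, one for each $n$. Rename step $j$ as $0$, let $t$ be the duration of the period, and put $P_n(u):=\sqrt t\,p(tu)$. By Lem. 6,
$$
\int_0^\infty e^{-cu}P_n(u)\,du\ \to\ \frac1{\sqrt{2c}}=\int_0^\infty\frac{e^{-cu}}{\sqrt{2\pi u}}\,du\qquad\text{for all }c>0.
$$
Pointwise convergence of Laplace transforms implies convergence of the distribution functions at all continuity points of the limit (Feller 1971, Sec. XIII.1, Thm. 2a). Hence $\int_0^uP_n\to\sqrt{2u/\pi}$ for all $u>0$. Each $P_n$ is nonincreasing, so comparison with difference quotients gives $P_n(1)\to(2\pi)^{-1/2}$.

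By Lem. 4 and rotation invariance, the expectation in Prop. 1 equals $|I|\,m_0\,p(t)/n$. This proves the assertion. ∎

## 5 Proof of Thm. 1 and 2

### 5.1 Nodes and heirs

We distinguish a node from the key that it currently holds. Nodes of the initial tree are called *initial*. A key is *extreme* if it is the smallest or the largest one.

**Lemma 7.** *The following hold under each of the three rules.*

*(a) Surviving nodes keep their relative positions. In particular, every ancestor of a node that was alive at step $j$ was itself alive at step $j$.*

*(b) A node that is alive at steps $j$ and $k$ holds, at step $k$, a key of $\mathcal S_{j,k}$.*

*(c) A key that is not deleted stays in its node or moves to an ancestor. If a non-extreme key in a node $v$ is deleted, its heir ends up in $v$ or in an ancestor of $v$. The only exception occurs under (K) when $v$ has no left child, and then the predecessor is held by a proper ancestor of $v$.*

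*Moreover, under (H) and (K):*

*(d) The heir of a spine key is a spine key for as long as it stays below $n$.*

*Proof.* Nodes are created as leaves, and a removed node has at most one child, whose subtree takes its place. This gives (a). The key in a node is only ever replaced by its heir, which gives (b). Part (c) follows from the rules, because the successor of a key without right subtree is held by an ancestor, and symmetrically for predecessors.

For (d), note that the spine nodes are those which lie in no right subtree. By (a) they remain on the spine while they live, and their ancestors are on the spine. If the smallest key is deleted, its heir is the new smallest key. Every other spine node has a left child, so (c) applies without exception. ∎

A *guided track* follows the heir, except that it switches to the predecessor in the exceptional case of (c). As long as it avoids extreme keys, the node holding it is only ever replaced by ancestors. By Lem. 1(a), extreme keys lie w.o.p. within distance $L$ of $0$ or $n$.

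### 5.2 The shape of the tree

Assume the hypotheses of Thm. 2. If $U>2n^2$, we discard everything before the last $2n^2$ deletions, which is allowed because the initial tree is then arbitrary. Thus $\tau:=t_T\le3n$, and $b:=\tau\wedge n$ satisfies $b/n\to y\wedge1$.

For $0\le s\le\tau$, let $j(s)$ be the first step with $t_T-t_{j(s)}\le s$. The remaining duration is then at least $s-1$. Put $\mathcal S(s):=\mathcal S_{j(s),T}$, and let $\mathcal L$ be the final set of spine keys.

**Lemma 8.** *With probability $1-O(1/n)$, the final tree has the following properties.*

*(a) $\mathcal S(z+2\eta)\cap(0,z]\subset\mathcal L$ for $0<z\le b-2\eta$.*

*(b) Every subinterval of $(0,b)$ of length $4\eta$ meets $\mathcal L$, and every $x\in\mathcal L\cap(4\eta,b]$ belongs to $\mathcal S(x-4\eta)$.*

*(c) No key has more than $L+1$ initial ancestors, and every subinterval of $(b,n)$ of length $10L\eta$ contains a key held by an initial node.*

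*(d) The subtree of any node created after step $j(n^{1/3})$ holds at most $30Ln^{1/3}$ keys.*

*Proof.* We work on the events of Lem. 1 and 3. If $y\le1$, we also assume that the initial height is at most $L$.

(a) By Lem. 3, an heir that starts at step $j(z+2\eta)$ and ends in $(0,z]$ must start to the left of $0$. When it crosses $0$, it lands on the smallest key. By Lem. 7(d), it stays on the spine from then on.

(b) Let $2\eta\le z\le b-2\eta$, and follow the heir of the smallest key at step $j(z)$. It ends in $(z-2\eta,z+2\eta)$, and on the spine. This proves the first claim.

From step $j(z-2\eta)$ on, this heir exceeds $L$ and is not the smallest key. Its node then has a left child and is only ever replaced by ancestors. Its final node was therefore alive at step $j(z-2\eta)$.

Given $x$ as in the second claim, take $z=x-2\eta$. The node of $x$ is a spine node with a larger key than the heir just described, and so it is an ancestor of the heir's node. By Lem. 7(a) and (b), $x\in\mathcal S(x-4\eta)$.

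(c) If $y>1$, then $b=n$. No initial node survives, since its key would have moved by more than $n$.

Let $y\le1$. The first claim follows from Lem. 7(a). For the second we may assume $b=\tau$. Let $z$ be the midpoint of the given interval, and start a guided track at step $0$ from a key $x_0$ within distance $L$ of $z-\tau$.

Until the track meets an extreme key, it is held by initial nodes, and each switch lowers the depth of its node in the initial tree. So it switches at most $L$ times, each time by at most $L$, and it follows heirs in between. By Lem. 3, it is within distance $2L\eta$ of $x_0+t_k$ at step $k$. Since $z-\tau\ge5L\eta$ and $z\le n-5L\eta$, it never meets an extreme key, and it ends in the given interval.

(d) Take a subinterval of $(0,n)$ of length $10Ln^{1/3}$, and start a guided track near its midpoint at step $j(n^{1/3})$. By Lem. 1(c), the track makes at most $3n^{1/3}$ moves, each of size at most $L$. So it stays in the interval and avoids extreme keys. The interval therefore contains a key held by a node that was alive at step $j(n^{1/3})$.

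By Lem. 7(a), no such node lies in the subtree of a node created later. The keys of that subtree are consecutive, so they lie in an interval of length at most $10Ln^{1/3}$. Now apply Lem. 1(a). ∎

### 5.3 Proof of Thm. 2

Put $w:=20L\eta$. Let $x$ be the $i$th smallest key. By Chernoff's bound, $|x-i|\le\eta$ w.o.p. We work on this event and on that of Lem. 8. Since $D_i\le n$, their complements contribute only $O(1)$ to $\mathbb ED_i$.

Every spine key larger than $x$ is held by an ancestor of $x$. Hence
$$
D_i\ \ge\ \Sigma_i:=\big|\mathcal L\cap(i+2w,\,b-2\eta]\big| .
$$

To bound the difference, let $v$ be a non-initial ancestor of $x$ whose key $x'$ satisfies $|x'-x|>w$. One half of the interval between $x$ and $x'$ lies in $(0,b)$ or in $(b,n)$. By Lem. 8(b) and (c), the interval contains a spine key or a key held by an initial node.

All keys of this interval lie in the subtree of $v$, which contains no initial node. So the interval contains a spine key. A right subtree contains no spine key, hence $x'>x$ and $v$ is on the spine. The left subtree of $v$ then holds all keys below $x'$ and contains no initial node. By Lem. 8(c), this forces $x'\le b+w$.

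Consequently, every ancestor of $x$ not counted by $\Sigma_i$ is of one of three kinds:

- It is initial. There are at most $L+1$ of these.
- It was created after step $j(n^{1/3})$. All of these lie in the subtree of the highest one, so there are at most $30Ln^{1/3}$.
- It holds a key of $\mathcal S(n^{1/3})$ in $[i-2w,i+2w]\cup[b-2\eta,b+w]$. By Prop. 1, the expected number of such keys is $O(wn^{-1/6})$.

It follows that
$$
\mathbb ED_i=\mathbb E\Sigma_i+O(n^{1/3}L^3).
$$

Now cut $(i+2w,b-2\eta]$ into intervals $(z,z']$ of length at most $\eta$. By Lem. 8(a) and (b),
$$
\mathcal S(z'+2\eta)\cap(z,z']\ \subset\ \mathcal L\cap(z,z']\ \subset\ \mathcal S(z-4\eta)\cap(z,z'].
$$
Since $z\ge2w$, both durations equal $(1+o(1))z$. Prop. 1 therefore gives
$$
\mathbb E\Sigma_i=(1+o(1))\int_{(i+2w,\,b-2\eta]}\frac{dz}{\sqrt{2\pi z}}+O(1)=\sqrt{\frac2\pi}\,\big(\sqrt b-\sqrt i\big)^++o(\sqrt n),
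$$
uniformly in $i$. The formula for $\mathbb E\bar D$ follows from $\int_0^b(\sqrt b-\sqrt z)\,dz=b^{3/2}/3$. This proves Thm. 2, and with it Thm. 1. ∎

## 6 Proof of Thm. 3

Under (S), an heir may return to an arc that it has found empty, so its jumps are no longer explicit. We pass to harmonic coordinates instead. Lem. 1 and Lem. 7(a)–(c) remain valid.

Let $\mathcal G_j$ be the complete history up to step $j$. Fix a step $K$, and for $j\le K$ put
$$
M_j(x):=\mathbb E\big[X_K^{j,x}\,\big|\,\mathcal G_j\big].
$$
This function is determined by the set of keys at step $j$. It is nondecreasing and satisfies $M_j(x+n)=M_j(x)+n$. Along any heir, $M_k(X_k)$ is a martingale.

A *block* is a period of duration between $L$ and $L+1$. The *copy from step $j$* is obtained by giving all keys alive at step $j$ new independent uniform values, and keeping all later choices. By Lem. 1(b), the original and the copy have w.o.p. the same keys after one block.

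**Lemma 9.** *W.o.p., for all keys $x$ and all steps $j\le k\le K$,*
$$
|M_j(x)-x|\le3\Lambda\qquad\text{and}\qquad|X_k^{j,x}-x|\le\Lambda^2\sqrt{1+t_k-t_j}.
$$

*Proof.* In the copy from step $j$, let $Z^\pm$ be the heirs of the keys nearest to the points $x\pm2\Lambda$. Reflection in these points, with all coins reversed, shows that $\mathbb E[Z_K^\pm\mid\mathcal G_j]=x\pm2\Lambda$.

W.o.p. we have $Z^-\le X^{j,x}\le Z^+$ during the first block, by Lem. 1. Afterwards the two systems agree, so the order persists. Taking conditional expectations proves the first bound.

For the second bound, use the coordinates with horizon $k$. Over each block, the martingale $M(X)$ changes w.o.p. by at most $7\Lambda$. Truncate larger increments and recentre, which w.o.p. causes a negligible change. By Azuma's inequality, the total change over $N$ blocks is w.o.p. at most $\Lambda\sqrt{LN}$. The claim follows. ∎

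For keys $x<x'$ at step $j$, consider the nonnegative martingale
$$
V_k:=M_k(X_k^{j,x'})-M_k(X_k^{j,x}).
$$

**Lemma 10.** *W.o.p., for every block from $j$ to $j'\le K$ and all keys with $3\Lambda<x'-x<n/2$,*
$$
\mathbb E\big[(V_{j'}-V_j)^2\,\big|\,\mathcal G_j\big]\ge\Lambda^{-17}.
$$

*Proof.* We condition on $\mathcal G_j$ and ignore negligible terms. Let $\kappa$ be the step at which $x$ is deleted, and let $x^-<x^+$ be its neighbours at that step. Put
$$
s:=7\log\Lambda,\qquad A:=\{s\le t_\kappa-t_j\le s+1\},\qquad W:=M_\kappa(x^+)-M_\kappa(x^-).
$$
Then $\mathbb P(A)\ge e^{-2s}=\Lambda^{-14}$.

On $A$, the heir of $x'$ is w.o.p. still away from $x$ at step $\kappa$. The coin of that step therefore chooses between two values of $V_\kappa$ that differ by $W$. By orthogonality of martingale increments,
$$
\mathbb E(V_{j'}-V_j)^2\ \ge\ \tfrac14\,\Lambda^{-14}\,\mathbb E[W\mid A]^2 .
$$
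It suffices to prove that $\mathbb E[W\mid A]\ge1/(70\Lambda)$.

Consider the copy from step $j$. Given $\kappa$, its keys at step $\kappa$ are independent and uniform. Let $g_i$ be the lengths of their gaps, and $W_i'$ the increments of the copy's harmonic coordinate across these gaps. Let $W'$ be the increment across the gap that contains the point $x$. We have $\sum_iW_i'=n$, and w.o.p. $W_i'\le7\Lambda$ by Lem. 9.

Put $\epsilon:=1/(28\Lambda)$. The expected number of gaps shorter than $\epsilon$ is at most $2n\epsilon$, so they carry at most $n/2$ of the sum in expectation. Rotation invariance gives
$$
\mathbb E[W'\mid A]=\frac1n\,\mathbb E\Big[\sum_ig_iW_i'\,\Big|\,A\Big]\ \ge\ \frac1{60\Lambda}.
$$

Let $B$ be the event that, in neither system, a key alive at step $j$ and within distance $2\Lambda$ of $x$ is still alive after step $\kappa$. Given $A$, each such key survives with probability at most $e^{-s/2}$. Hence $\mathbb P(B^c\mid A)=O(\Lambda^{-5/2})$.

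On $B$, the two systems agree within distance $2\Lambda$ of $x$ from step $\kappa$ on, and w.o.p. everywhere from step $j'$ on. The heirs of $x^\pm$ w.o.p. do not leave this neighbourhood before step $j'$, so they follow the same paths in both systems. Conditioning on the history of both systems up to step $\kappa$ yields
$$
\mathbb E[W\mid A]\ \ge\ \mathbb E[W'\mathbf 1_B\mid A]\ \ge\ \frac1{60\Lambda}-O(\Lambda^{-3/2})\ \ge\ \frac1{70\Lambda}.\qquad∎
$$

**Lemma 11.** *If $1\le t:=t_k-t_j\le2n^2$, then $\mathbb E|\mathcal S_{j,k}|=O(\Lambda^{11}n/\sqrt t)$.*

*Proof.* Put $d:=\sqrt t/\Lambda^{10}$. The claim is trivial if $d<\Lambda$, so assume $d\ge\Lambda$. Consider a period of $N:=\lceil\Lambda^{18}d^2\rceil$ blocks, and let $K$ be its last step. Condition on the history at its start, outside a negligible event.

Take two keys at distance at most $d$, so that initially $V\le7d$. Stop at the first block boundary where their heirs are within distance $3\Lambda$ or where $V\ge28d$. Let $\nu$ be the number of blocks used.

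By optional stopping, the second alternative has probability at most $1/4$. The stopped martingale is w.o.p. at most $42d$, and before stopping the heirs are w.o.p. at distance less than $n/2$. So Lem. 10 gives
$$
\Lambda^{-17}\,\mathbb E(\nu\wedge N)\le(42d)^2+o(1),
$$
and therefore $\mathbb P(\nu\ge N)=o(1)$. Thus, with probability at least $1/2$, the two heirs come within distance $3\Lambda$ during the period. By Lem. 1(a), w.o.p. at most $9\Lambda$ distinct heirs then lie between them, and this number never increases.

Cut the circle into $\lceil n/d\rceil$ arcs of length at most $d$. Apply the above to the first and last element of $\mathcal S_{j,\cdot}$ in each arc. If the expected size of $\mathcal S_{j,\cdot}$ is $a$ at the start of the period, it is at most $a/2+O(\Lambda n/d)$ at the end. After $\lceil L\rceil$ such periods it is $O(\Lambda n/d)$. Their total duration is at most $\Lambda^{20}d^2=t$. ∎

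*Proof of Thm. 3.* If $U\ge n^3$, discard everything before the last $n^3$ deletions. In either case $\tau:=t_T\le2n^2$. Define $j(s)$ as in Sec. 5.2. The quantity $n\bar D$ is at most the sum of the sizes of all subtrees.

The initial nodes contribute $O(nL)$ to the expected sum if the initial tree is shallow. If $U\ge n^3$, they contribute $O(n\Lambda^{11})$, by Lem. 7(b) and Lem. 11.

By Lem. 9 and Lem. 7(c), w.o.p. every subinterval of $(0,n)$ of length $3\Lambda^2\sqrt{1+s}$ contains a key held by a node that was alive at step $j(s)$. To see this, follow the heir of a key near its midpoint. As in the proof of Lem. 8(d), a node created after step $j(s)$ therefore has a subtree of size $O(\Lambda^2\sqrt{1+s})$.

For $s>8$, Lem. 11 shows that the expected number of final nodes created after step $j(s)$ and alive at step $j(s/4)$ is $O(\Lambda^{11}n/\sqrt s)$. These nodes contribute $O(\Lambda^{13}n)$. We sum over the $O(\log n)$ values $s=\tau,\tau/4,\tau/16,\dots$ that exceed $8$. The remaining nodes contribute $O(\Lambda^2n)$. Hence
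$$
\mathbb E\bar D=O(\Lambda^{13}\log n)=O(\log^{53}n).\qquad∎
$$
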